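\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On Universality for Non-Hermitian and Multi-Matrix\\ Invariant Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a real or complex $n\times n$ matrix, with no symmetry imposed, whose density is
proportional to $\exp\{-\frac{\beta n}{2}\Re\Tr V(M,M^*)\}$, where $V$ is any confining
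noncommutative polynomial. We show that the spectrum near a typical eigenvalue has Ginibre
statistics. If the model has a large $n$ limit, this holds at every point of the bulk, and on the
real axis the orthogonal ensembles converge to the Pfaffian real Ginibre process. We assume
neither convexity, nor weak coupling, nor bi-invariance. We also obtain the Tracy-Widom law for
uniformly convex models of several real symmetric or Hermitian matrices at arbitrary coupling.
Both results rest on one fact. Up to a vanishing error in total variation, every confining polynomial matrix
model is a sum of two independent matrices, one of which is Gaussian and of macroscopic size.
\end{abstract}

\section{Introduction and main results}\label{sec:1}

The subject of this paper is the random $n\times n$ matrix $M$ with the distribution
\begin{equation}\label{model0}
Z_{n,\beta}^{-1}\exp\Big\{-\frac{\beta n}{2}\Re\Tr V(M,M^*)\Big\}\,dM .
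\end{equation}
Here $V$ is a polynomial in two noncommuting variables. Its coefficients and the entries of $M$
lie in $\mathbb F=\mathbb R$ for $\beta=1$ and in $\mathbb F=\mathbb C$ for $\beta=2$. The law is
invariant under orthogonal, respectively unitary, conjugation. According to the universality
conjecture, on the scale of their spacing the eigenvalues depend on $V$ only through their
mean density.

If $M$ is restricted by $M=M^*$, the eigenvalues form a log-gas and the conjecture is well
understood. For $\beta=2$ it was proved in \cite{PS,DKMVZ}. For $\beta=1$, Deift and Gioev
\cite{DG} treated essentially monomial potentials, and Shcherbina \cite{S09} treated even analytic
potentials with a one-interval spectrum. The latter paper is our starting point. Several intervals and
general $\beta$ were covered later, see \cite{S11,BEY} and the recent work \cite{BH}. All these
proofs begin with the explicit joint density of the eigenvalues.

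No such formula is available once the restriction $M=M^*$ is dropped, because $\Tr V$ then depends
on the whole Schur form of $M$. Local statistics have been found for Gaussian potentials, for their
fixed trace and squared trace modifications \cite{ACV}, and for the different model in which $M$ is forced
to be normal \cite{AHM}. For bi-invariant potentials $V(M^*M)$ the density is known on the global
and mesoscopic scales \cite{GKZ,BES}. Bulk universality has been proved for non-Hermitian matrices with independent
entries \cite{TV,MO,O,DY}, but to our knowledge its counterpart for (\ref{model0}) has remained
open, even for a general small quartic perturbation of the Gaussian potential. The same
obstacle arises for several interacting Hermitian matrices. There Figalli and Guionnet \cite{FG}
proved universality, including the Tracy-Widom law, when the interaction is sufficiently weak.

Let us describe the limits. Let $G$ be the Ginibre matrix, with independent centered Gaussian
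entries in $\mathbb F$ and $\E|G_{ij}|^2=1/n$. The eigenvalues of $\sqrt nG$ converge, with all
correlation functions, to a point process $\Gin_\beta$ on $\mathbb C$. The process $\Gin_2$ is
determinantal \cite{Gi}, with the kernel
\begin{equation}\label{kernel}
\pi^{-1}e^{\zeta\bar\zeta'}e^{-(|\zeta|^2+|\zeta'|^2)/2}.
\end{equation}
Seen from one of its points, with that point removed, it becomes the process $\Gin_2^{!}$, whose kernel has
$e^{\zeta\bar\zeta'}-1$ in place of $e^{\zeta\bar\zeta'}$. The process $\Gin_1$ is Pfaffian with a
locally bounded $2\times2$ matrix kernel \cite{BS,FM}. It is symmetric about the real axis and has
real points. Their number $\mathcal N_\ell$ in an interval of length $\ell$ satisfies (see \cite{BS,TZ1,TZ2})
\begin{equation}\label{realpts}
\E\mathcal N_\ell=\frac{\ell}{\sqrt{2\pi}},\qquad \mathrm{Var}\,\mathcal N_\ell=O(\ell),\qquad
\E(-1)^{\mathcal N_\ell}=\mathrm{erfc}(\ell/\sqrt2).
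\end{equation}

We work with a more general form of (\ref{model0}). Let $B=(B_1,\dots,B_d)$ be further
$n\times n$ matrices over $\mathbb F$, let $\nu_n$ be any $\sigma$-finite measure, and let $(M,B)$ have
the probability distribution
\begin{equation}\label{model}
Z_{n,\beta}^{-1}\exp\Big\{-\frac{\beta n}{2}\Re\Tr V(M,M^*,B,B^*)\Big\}\,dM\,\nu_n(dB),
\end{equation}
with a fixed polynomial $V$. A point mass $\nu_n$ gives a model with external sources, and the Lebesgue
measure gives a multi-matrix model. We write $\av{A}=n^{-1}\Tr A$, $\|A\|$ for the operator norm,
$\|A\|_2$ for the Hilbert-Schmidt norm, and $\|B\|=\max_i\|B_i\|$. We use two conditions.

\begin{description}
\item[C1.] \textit{There is $R$ such that $\PP\{\max(\|M\|,\|B\|)>R\}\to0$.}
\item[C2.] \textit{For every word $w$, $\av{w(M,M^*)}$ converges in probability to a nonrandom limit.}
\end{description}

Condition C1 says that $V$ is confining. It puts no restriction on the lower order terms
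(cf.\ \cite{GMS2} for Hermitian matrices).

\begin{proposition}\label{p:conf}
Condition C1 holds for (\ref{model0}) if $V=(M^*M)^l+V_1$, where $l\ge2$ and $V_1$ is any
polynomial of degree less than $2l$.
\end{proposition}

Our main result is the following.

\begin{theorem}\label{thm:1}
Let $z_1,\dots,z_n$ be the eigenvalues of the matrix $M\in\mathbb F^{n\times n}$ of (\ref{model}), and assume C1 and C2.

(i) The measure $n^{-1}\sum\delta_{z_j}$ converges weakly in probability to a probability measure with
a bounded density $\rho$. Let the bulk $\Omega$ be the set of points near which $\rho$ is essentially bounded away from
zero. Then $\int_\Omega\rho=1$, and $\rho$ is real analytic on $\Omega$.

(ii) For every $z_0\in\Omega$ the point process
\[
\big\{\sqrt{\pi n\rho(z_0)}\,(z_j-z_0)\big\}_{j=1}^n
\]
converges in distribution to $\Gin_1$ if $\beta=1$ and $z_0\in\mathbb R$, and to $\Gin_2$ in all other cases.
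\end{theorem}

As a consequence we obtain, for these ensembles, the square root relation between the densities of real
and complex eigenvalues proposed in \cite{Ta}.

\begin{corollary}\label{c:1}
Let $\beta=1$, assume C1 and C2, and let $\Delta\subset\Omega\cap\mathbb R$ be a compact interval. Then
$n^{-1/2}\#\{j:z_j\in\Delta\}\to\int_\Delta\sqrt{\rho(x)/2}\,dx$ in probability.
\end{corollary}

Condition C2 says that the model has a large $n$ limit. It is known for bi-invariant potentials and in
perturbative and convex regimes \cite{GKZ,GMS1,Je}, and it may fail when several phases coexist.
It is needed only to speak of a nonrandom density. Universality holds without it.

\begin{theorem}\label{thm:2}
Assume only C1. Let $\delta_n\to0$ and $\sqrt n\,\delta_n\to\infty$. Choose an index $i$ uniformly at random,
and let $N_i=\#\{j:|z_j-z_i|\le\delta_n\}$. Then for $\beta=1,2$ the point process
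$\{\sqrt{N_i}\,(z_j-z_i)/\delta_n\}_{j\ne i}$ converges in distribution to $\Gin_2^{!}$.
\end{theorem}

We do not treat the edge of the non-Hermitian spectrum. For symmetric matrices our method
reaches the edge, and for convex potentials it removes the weak coupling assumption of \cite{FG}.

\begin{theorem}\label{thm:3}
Let $M_1,\dots,M_d$ be real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices with joint density proportional to
$\exp\{-\frac{\beta n}2\Re\Tr V(M_1,\dots,M_d)\}$, where $V$ is a polynomial. Suppose that
$\Re\Tr V-c\sum\Tr M_i^2$ is convex for some $c>0$ and all $n$. Then there are nonrandom $E_n$ and
$\gamma_n\asymp1$ such that $\gamma_nn^{2/3}(\lambda_{\max}(M_1)-E_n)$ converges in distribution to the
Tracy-Widom law of index $\beta$.
\end{theorem}

All three theorems are derived from a structural property of matrix models.

\begin{theorem}\label{thm:4}
Let $M$ in (\ref{model}) range over all real, all complex, real symmetric or Hermitian matrices.
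Let $G$ be the Ginibre, GOE or GUE matrix of the same type, with off-diagonal variance $1/n$.
For every $R$ there is $t_0>0$, depending only on $V$ and $R$, with the following property. For $0<t\le t_0$ there
is a random matrix $Y$ of the same type, independent of $G$, such that $\|Y\|\le R+1$ and
\[
d_{TV}\big(M,\;Y+\sqrt t\,G\big)\le\PP\{\max(\|M\|,\|B\|)>R\}+Ce^{-c\sqrt n}.
\]
\end{theorem}

Extracting a Gaussian component by a reversed heat flow is an idea from \cite{EPRSY}. There the entries are
independent and the time tends to zero. Here we reverse the flow for a fixed time, working with the
logarithm of the density in the algebra of trace polynomials. The forward flow on this algebra was studied in
\cite{Ce,DHK,Je}.

Theorem \ref{thm:4} tells us little about $Y$, so we need the local statistics of $Y+\sqrt tG$
for an arbitrary bounded $Y$. For complex matrices the two-point function was found in \cite{AS}.
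We give a proof for all correlation functions and both values of $\beta$. Its scheme, a partial Schur
decomposition followed by a duality formula for determinants, is that of \cite{MO,O,DY}. The use of
signs of determinants for real eigenvalues comes from \cite{TZ2}, see also \cite{O}.

Section \ref{sec:2} contains the proofs of the theorems. The lemmas used there and Proposition \ref{p:conf} are proved in Section
\ref{sec:3}. The letters $C,c$ stand for positive constants that do not depend on $n$.

\section{Proof of the main results}\label{sec:2}

\noindent{\it Proof of Theorem \ref{thm:4}.}
Let $G_s$ be the matrix Brownian motion with $G_1$ distributed as $G$. For functions of $(M,B)$ put
\[
\mathcal LF=\tfrac12\E\,D^2F[G,G],\qquad \Gamma(F,F')=n^2\,\E\,DF[G]\,DF'[G],
\]
where $D$ is the derivative in $M$. Then $\mathcal L$ is the generator of $G_s$, and
\begin{equation}\label{HJ}
(\partial_s+\mathcal L)e^{-n^2F_s}=-n^2\big(\partial_sF_s+\mathcal LF_s-\tfrac12\Gamma(F_s,F_s)\big)e^{-n^2F_s}.
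\end{equation}
We look for $F_s$ that makes the bracket very small, starting from $F_0=\frac\beta4\av{V+V^*}$.

A monomial is a formal product $\mu=\av{w_1}\cdots\av{w_j}$, where the $w_i$ are nonempty words in
$M,M^*,B,B^*$, taken up to cyclic rotation. Its degree is the total length $|\mu|=\sum|w_i|$. If each of $G',G''$ is
$G$ or $G^*$, then $\E G'_{ij}G''_{kl}=n^{-1}(a\delta_{il}\delta_{jk}+a'\delta_{ik}\delta_{jl})$ with
$a,a'\in\{0,1\}$, and $a'=0$ for $\beta=2$. Therefore
\begin{equation}\label{wick}
\begin{aligned}
\E\av{G'PG''Q}&=a\av P\av Q+a'n^{-1}\av{P^TQ},\\
\E\av{G'P}\av{G''Q}&=n^{-2}\big(a\av{PQ}+a'\av{P^TQ}\big).
\end{aligned}
\end{equation}
For $\beta=1$ the transpose of a word is a word. So these rules define $\mathcal L$ and $\Gamma$ on formal finite sums
$F=\sum F^\mu\mu$. We introduce the seminorms
\[
\|F\|_{\theta,j}=\sum_\mu|F^\mu|\,\omega(\mu)\,\theta^{|\mu|}|\mu|^j,\qquad
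\omega(\mu)=\prod_i(1+|w_i|)^{-2}.
\]
The weight $\omega$ is chosen so that the second order operator $\mathcal L$ costs only one power of the degree.

\begin{lemma}\label{l:norm}
There is an absolute constant $C_0$ such that for $\theta\ge1$ and $F$ of degree at most $\sqrt n$
\[
\|\mathcal LF\|_{\theta,3}\le C_0\|F\|_{\theta,4},\qquad
\|\Gamma(F,F)\|_{\theta,3}\le C_0\|F\|_{\theta,3}\|F\|_{\theta,4}.
\]
\end{lemma}

We may assume that $\sqrt n\ge\deg V$. Let $\Pi$ delete the monomials of degree larger than $\sqrt n$, and
consider the finite system of ordinary differential equations
\begin{equation}\label{ode}
\partial_sF_s=\Pi\big(-\mathcal LF_s+\tfrac12\Gamma(F_s,F_s)\big).
\end{equation}
Its solution takes real values on matrices. This is clear for $\beta=1$, and for $\beta=2$ the system commutes
with the antilinear involution $\av w\mapsto\av{w^*}$. Put
\[
\theta_1=8(R+2),\qquad \alpha=C_0(2+\|F_0\|_{e\theta_1,3}),\qquad \theta(s)=\theta_1e^{1-\alpha s}.
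\]
By Lemma \ref{l:norm}, for $s\le1/\alpha$ the right derivative of $\|F_s\|_{\theta(s),3}$ is at most
\[
\big(-\alpha+C_0+C_0\|F_s\|_{\theta(s),3}\big)\|F_s\|_{\theta(s),4}.
\]
Hence $\|F_s\|_{\theta(s),3}$ does not increase. The constant term of $F_s$ does not enter the right side of
(\ref{ode}). Thus the solution exists on $[0,1/\alpha]$, and $\|F_s\|_{\theta_1,3}\le C$ there.

On the set $\mathcal K=\{\|M\|\le R+2,\ \|B\|\le R\}$ the value of a monomial is bounded by
\begin{equation}\label{eval}
(R+2)^{|\mu|}\le2^{-|\mu|}\omega(\mu)\theta_1^{|\mu|},
\end{equation}
since $(1+l)^2\le4^l$. The bracket in (\ref{HJ}) equals $-\frac12(1-\Pi)\Gamma(F_s,F_s)$, and
$\|\Gamma(F_s,F_s)\|_{\theta_1,3}\le C\sqrt n$. Consequently
\begin{equation}\label{resid}
\big|(\partial_s+\mathcal L)e^{-n^2F_s}\big|\le Cn^32^{-\sqrt n}e^{-n^2F_s}\quad\hbox{on }\mathcal K.
\end{equation}
Let $v_s=-n^2\E\{G\,DF_s[G]\}$ on $\mathcal K$, and $v_s=0$ elsewhere. A monomial $\mu$ contributes to $v_s$ at most
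$2|\mu|$ matrices of norm at most $(R+2)^{|\mu|}$. So $\|v_s\|\le C$ by (\ref{eval}).

Let $\mathbf W$ be the $\sigma$-finite measure under which $(M_0,B)$ has the distribution $dM\,\nu_n(dB)$ and
$M_s=M_0+G_s$ for $0\le s\le t$. It is invariant under time reversal. Let $\PP'$ be the law of the diffusion
$dM_s=v_s\,ds+dG_s$ started from (\ref{model}). Consider the events
\[
\mathcal A_0=\{\|M_t\|\le R+1,\ \|B\|\le R\},\qquad
\mathcal A=\mathcal A_0\cap\{\sup\nolimits_{s\le t}\|M_s-M_t\|\le1\}.
\]
On $\mathcal A$ the path stays in $\mathcal K$. By the formulas of Girsanov and It\^o and by (\ref{resid}), on $\mathcal A$
\begin{equation}\label{girs}
\begin{aligned}
\frac{d\PP'}{d\mathbf W}&=Z_{n,\beta}^{-1}e^{-n^2F_t(M_t,B)}
\exp\Big\{-\int_0^t\big[e^{n^2F_s}(\partial_s+\mathcal L)e^{-n^2F_s}\big](M_s,B)\,ds\Big\}\\
&=Z_{n,\beta}^{-1}e^{-n^2F_t(M_t,B)}\big(1+O(e^{-c\sqrt n})\big).
\end{aligned}
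\end{equation}
Let $\PP''$ be the probability measure proportional to $e^{-n^2F_t(M_t,B)}\mathbf 1_{\mathcal A_0}\mathbf W$.
(If $\mathbf W(\mathcal A_0)=0$, the theorem is trivial.) By time reversal, under $\PP''$ the process
$M_{t-s}-M_t$ is a Brownian motion independent of $Y=M_t$. In particular $M_0=Y+\sqrt tG$.

If $t_0\le1/\alpha$ is small, then $t\|v_s\|\le1/2$, and $\sup_{s\le t}\|G_s\|\le1/4$ with probability
$1-O(e^{-cn})$. Hence
\[
\PP'(\mathcal A^c)\le\PP\{\max(\|M\|,\|B\|)>R\}+Ce^{-cn},\qquad \PP''(\mathcal A^c)\le Ce^{-cn}.
\]
By (\ref{girs}), the two measures conditioned on $\mathcal A$ are at distance $O(e^{-c\sqrt n})$. Comparing the two laws of $M_0$
proves the theorem. $\square$

\medskip
We now study $X=Y_n+G$, where $G$ is the Ginibre matrix and $Y_n\in\mathbb F^{n\times n}$ is nonrandom.
Assume that $\|Y_n\|\le C$ and that $\av{w(Y_n,Y_n^*)}$ converges for every word $w$. The index $n$ may run over a
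subsequence. The limits are the moments of an element $y$ of a von Neumann algebra with a tracial state, which
we also denote by $\av\cdot$. Write $|A|^2=A^*A$ and
\[
\Omega_y=\{z\in\mathbb C:\av{|y-z|^{-2}}>1\},
\]
where the value $+\infty$ is allowed. This set is open by lower semicontinuity. For $z\in\Omega_y$ put $A=y-z$ and
\begin{equation}\label{H}
H=(A^*A+\eta^2)^{-1},\qquad\widetilde H=(AA^*+\eta^2)^{-1},
\end{equation}
where $\eta=\eta(z)>0$ is the unique solution of $\av H=1$. Set
\begin{equation}\label{par}
\begin{gathered}
g=\av{AH},\quad h=\av{H^2},\quad p=\av{AH^2},\quad q=\av{AHAH},\quad r=\eta^2\av{H\widetilde H},\\
\sigma=\sigma(z)=r+|p|^2/h,\qquad b=q-p^2/h.
\end{gathered}
\end{equation}
We shall often use $AH=\widetilde HA$ and $AHA^*=1-\eta^2\widetilde H$. The function $\sigma/\pi$ is the density
of the Brown measure of $y$ plus a free circular element. That measure was studied in \cite{Zh,BYZ}; we give a direct proof of
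the properties we need.

\begin{lemma}\label{l:dens}
The function $\sigma$ is real analytic on $\Omega_y$, $0<\sigma\le1$, and $\int_{\Omega_y}\sigma=\pi$. If
$z_0\notin\Omega_y$, then $\sigma\mathbf 1_{\Omega_y}$ is not essentially bounded away from zero near $z_0$.
\end{lemma}

\begin{proposition}\label{p:gin}
Let $z^{(n)}\to z_0\in\Omega_y$, and suppose that one of the following holds:
\[
\hbox{(a) }\beta=2;\qquad\hbox{(b) }\beta=1,\ z^{(n)}\in\mathbb R;\qquad\hbox{(c) }\beta=1,\ \Im z_0>0.
\]
Then $\sqrt{n\sigma(z_0)}\,(\spec X-z^{(n)})$ converges to $\Gin_2$ in cases (a), (c) and to $\Gin_1$ in case (b).
The convergence holds in distribution and for all moments of local counts. In case (b) the real points converge
to the real points of $\Gin_1$.
\end{proposition}

Since the sequence $z^{(n)}$ is arbitrary, the convergence is locally uniform in the base point in each of the three cases.
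The number of points of $\Gin_2$ in a square of side $\ell$ has mean $\ell^2/\pi$ and variance $O(\ell)$.
We cut a region into squares of side $\ell/\sqrt n$, apply the triangle inequality in $L^2$, and let $n\to\infty$ and then $\ell\to\infty$.
In this way case (a) for $\beta=2$, or case (c) for $\beta=1$, implies
\begin{equation}\label{lln}
\frac{\#\{\lambda\in\spec X:|\lambda-z|\le\delta_n\}}{n\delta_n^2}\to\sigma(z),\qquad
\frac1n\sum_{\lambda\in\spec X}\varphi(\lambda)\to\frac1\pi\int_{\Omega_y}\varphi\,\sigma
\end{equation}
in probability. The first limit is locally uniform in $z\in\Omega_y\setminus\mathbb R$. The second holds at first for
$\varphi\in C_c(\Omega_y\setminus\mathbb R)$, and then for all bounded continuous $\varphi$, because the total mass is one.

\medskip
\noindent{\it Proof of Proposition \ref{p:gin}.}
We write $Y=Y_n$, $z=z^{(n)}$, and use (\ref{H}), (\ref{par}) with $A=Y-z$. For large $n$ these quantities are
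well defined, and they converge to their values for $(y,z_0)$. By $C_{n,k}$ we denote positive constants that depend on $n$, $k$ and
the case, but not on $Y$ or $z$.

Almost surely the spectrum of $X$ is simple. Its $k$-dimensional invariant subspaces over $\mathbb F$ then correspond to the
$k$-point subsets $\Lambda\subset\spec X$, which for $\beta=1$ must be closed under conjugation. For $\beta=1$
we always take $k=2m$. Let $W\in\mathbb F^{n\times k}$ satisfy $W^*W=1$, and let the subscript $W$ denote
compression to the orthogonal complement of its range. Put
\[
D_W(\Lambda)=\prod_{\lambda\in\Lambda}\det(X_W-\lambda)\quad(\beta=1),\qquad
D_W(\Lambda)=\prod_{\lambda\in\Lambda}|\det(X_W-\lambda)|^2\quad(\beta=2).
\]
Invariant subspaces are the zeros of the vector field $(1-WW^*)XW$ on the Grassmannian. At a zero, its derivative is
$K\mapsto X_WK-KT$ with $T=W^*XW$, and the real determinant of this map is $D_W(\spec T)$. Denote its sign by $\epsilon(\Lambda)$.
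The Gaussian blocks $W^*XW$, $(1-WW^*)XW$ and $X_W$ are independent. So the Kac-Rice formula gives
\begin{equation}\label{KR}
\E\sum_{|\Lambda|=k}\epsilon(\Lambda)f(\Lambda)=C_{n,k}\int_{\mathbb F^{k\times k}}dT\,f(\spec T)
\int dW\,e^{-\frac{\beta n}2\|YW-WT\|_2^2}\;\E D_W(\spec T),
\end{equation}
where $dW$ is the invariant probability measure. The formula also holds without $\epsilon$ and with $|D_W|$ in place of $D_W$.
Note that $\epsilon=1$ unless $\beta=1$ and $\Lambda$ contains real points.

In cases (a), (b) write $\Lambda=\{z+\zeta_j/\sqrt n\}_{j=1}^k$ and $Z=\diag(\zeta_j)$. Define
\begin{equation}\label{E}
\begin{gathered}
\mathcal E(\zeta)=\big[e^{-n\eta^2}\det(|A|^2+\eta^2)\big]^{\beta k/2}e^{-\beta\sqrt n\Re(\bar g\tr Z)},\\
\Psi(\zeta)=\int\exp\Big\{\frac\beta2\tr U^*ZUZ^\dagger\Big\}dU .
\end{gathered}
\end{equation}
For $\beta=2$, $Z^\dagger=Z^*$ and $U$ is uniform on the unitary $k\times k$ matrices. For $\beta=1$,
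$Z^\dagger=Z^T$ and $U$ is uniform on the antisymmetric unitary matrices. In case (c), $\Lambda$ consists of
$m$ points $z+\zeta_j/\sqrt n$ and their conjugates, and $Z,\mathcal E,\Psi$ are defined as in case (a) with $m$ points.
In all cases put
\[
J(W)=\frac{\det(|A_W|^2+\eta^2)}{\det(|A|^2+\eta^2)},\qquad
I(T)=\int e^{-\frac{\beta n}2\|YW-WT\|_2^2}J(W)^{\beta k/2}\,dW,
\]
and $d_+=k+\beta k(k-1)/2$, $d_-=\beta k^2-d_+$.

\begin{lemma}\label{l:ferm}
Uniformly in $W$ and in bounded $\zeta$, with repeated points allowed, in cases (a), (b)
\[
\E D_W(\Lambda)=C_{n,k}\,\mathcal E(\zeta)J(W)^{\beta k/2}
\Big(h^{-d_-/2}e^{-\frac\beta2\Re(\bar b\tr Z^2)}\Psi(\sqrt\sigma\zeta)+o(1)\Big).
\]
In case (c) the bracket is replaced by $\kappa\,e^{-\Re(\bar b\tr Z^2)}\Psi(\sqrt\sigma\zeta)+o(1)$, where
$\kappa\ne0$ depends only on $y,z_0,m$.
\end{lemma}

In cases (a), (b) we substitute $T=z+S/\sqrt n$. In case (c) we identify $\mathbb R^{2m}$ with the row vectors
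$u\in\mathbb C^m$. Let $\mathcal O$ be the orbit of the map $u\mapsto zu$ under orthogonal conjugation. Its tangent space consists of the
antisymmetric antilinear maps. So, up to an orthogonal conjugation, which does not change $I(T)$, a matrix $T$ near $\mathcal O$ has the form
\begin{equation}\label{tube}
u\mapsto zu+n^{-1/2}(uS+\bar uS'),\qquad S,S'\in\mathbb C^{m\times m},\quad S'=S'^T.
\end{equation}
Let $N(T)^2=\|T\|_2^2-\sum_{\lambda\in\spec T}|\lambda|^2$ be the squared norm of the strictly triangular part of a complex
Schur form of $T$.

\begin{lemma}\label{l:bos}
Let $\spec T=\Lambda$ with bounded $\zeta$. Then
\begin{equation}\label{dom}
\mathcal E(\zeta)I(T)\le C\,C_{n,k}\,(1+N(T)^2)^{-cn}.
\end{equation}
With the same $C_{n,k}$, for bounded $S$ in cases (a), (b)
\[
\mathcal E(\zeta)I(T)=C_{n,k}\Big((h\sigma)^{\beta k^2/2}h^{-d_+/2}
e^{-\frac\beta2\sigma\|S\|_2^2+\frac\beta2\Re(\bar b\tr S^2)}+o(1)\Big).
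\]
In case (c), for bounded $S,S'$, the bracket is replaced by
$\kappa'e^{-\sigma\|S\|_2^2+\Re(\bar b\tr S^2)-\mathcal Q(S')}+o(1)$. The number $\kappa'>0$ and the quadratic form
$\mathcal Q$ depend only on $y,z_0,m$.
\end{lemma}

{\it Cases (a) and (b).} Let $f$ be bounded and measurable, with bounded support. We insert the two lemmas into (\ref{KR}) and use
(\ref{dom}) for dominated convergence. The factors containing $\mathcal E$, $b$ and $h$ cancel, and $\sigma^{\beta k^2/2}$ is the
Jacobian of $S\mapsto\sqrt\sigma S$. Hence
\begin{equation}\label{univ}
\E\sum_{|\Lambda|=k}\epsilon(\Lambda)f\big(\sqrt{n\sigma(z_0)}(\Lambda-z)\big)
=C_{n,k}\Big(\int f(\spec S)\Psi(\spec S)e^{-\frac\beta2\|S\|_2^2}dS+o(1)\Big).
\end{equation}
This applies in particular to $Y=0$, $z=0$, where $\sigma=1$. In that case take $f\ge0$ supported on small non-real configurations.
The left side is bounded and $\Psi(0)=1$, so the constants in (\ref{univ}) are bounded in $n$. It follows that
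\emph{the left side of (\ref{univ}) differs by $o(1)$ from its value for the Ginibre matrix}.
Since $\Gin_2$ is determined by its moments, case (a) is proved.

In case (b) we also need a bound without signs. By H\"older's inequality,
\[
\E|D_W(\Lambda)|\le\prod_{\lambda\in\Lambda}\big(\E|\det(X_W-\lambda)|^k\big)^{1/k}.
\]
Each factor is given by Lemma \ref{l:ferm}, applied to $m$ copies of $\lambda$ and $m$ copies of $\bar\lambda$. So
$\E|D_W|\le CC_{n,k}\mathcal E(\zeta)J(W)^{k/2}$. For $f\ge0$ supported in a fixed bounded set this gives
\begin{equation}\label{unsigned}
\E\sum_{|\Lambda|=k}f\big(\sqrt n(\Lambda-z)\big)\le C\int f(\spec S)\big(1+\|S\|_2^2/n\big)^{-cn}dS.
\end{equation}

\begin{lemma}\label{l:spin}
Relations (\ref{univ}) and (\ref{unsigned}) for all even $k$ imply the proposition in case (b).
\end{lemma}

{\it Case (c).} The matrix $T$ is within $\delta=N(T)+O(n^{-1/2})$ of a normal matrix with spectrum $\{z,\bar z\}$. Hence
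the real matrix $(T-\Re z)/\Im z$ is within $C\delta$ of an antisymmetric orthogonal one, that is,
$\mathrm{dist}(T,\mathcal O)\le C\delta$. By (\ref{dom}) we may therefore use the coordinates (\ref{tube}) and dominated convergence.
In these coordinates $\zeta=\spec S+o(1)$. After the integration over $\mathcal O$ and $S'$ we are left with the integral
(\ref{univ}) of case (a). Thus the $m$th correlation measure of the rescaled process is, in the vague sense,
\begin{equation}\label{cm}
c_{n,m}\,(\varrho_m+o(1)),\qquad c_{n,m}=C_{n,2m}\,\kappa_m(z_0).
\end{equation}
Here $\varrho_m$ is the correlation measure of $\Gin_2$. The number $\kappa_m(z_0)$ is nonzero, and so it is positive. It is continuous in $z_0$,
since (\ref{cm}) holds for every sequence $z^{(n)}\to z_0$. It remains to show that $c_{n,m}\to1$.

By the universality principle of \cite{TVK}, if $\av{Y_n^*Y_n}$ is bounded, the empirical eigenvalue measures of $Y_n+G$ for real and for complex $G$
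differ by a measure that tends weakly to zero in probability. So by case (a) the second limit in (\ref{lln}) is valid for $\beta=1$ as well.
Comparing it with (\ref{cm}), we get $C_{n,2}\int\varphi\kappa_1\sigma\to\int\varphi\sigma$ for every continuous $\varphi\ge0$
with compact support in $\Omega_y\cap\{\Im z>0\}$. Hence $\kappa_1$ is constant and $c_{n,1}\to1$.

Let $m\ge2$ and assume that $c_{n,j}\to1$ for $j<m$. Let $\mathcal N,\mathcal N'$ count the rescaled points in two discs of radius
$\ell$, and let $\mathcal N^{(1)},\dots,\mathcal N^{(m-2)}$ count them in unit discs. For $\Gin_2$ these counts have means $\ell^2$ and $1$, and
$\mathcal N$ has variance $v_\ell=O(\ell)$. By (\ref{cm}) and (\ref{kernel}),
\[
0\le\E\,(\mathcal N-\mathcal N')^2\prod_i\mathcal N^{(i)}
=c_{n,m-1}(2\ell^2+o(1))-c_{n,m}(2\ell^2-2v_\ell+o(1)),
\]
as first $n\to\infty$ and then the discs move away from each other. Letting $\ell\to\infty$, we obtain $\limsup c_{n,m}\le1$.
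On the other hand, Jensen's inequality $\E\mathcal N^m\ge(\E\mathcal N)^m$ gives $\liminf c_{n,m}\ge1-O(\ell^{-2})$.
Thus $c_{n,m}\to1$. $\square$

\medskip
\noindent{\it Proof of Theorem \ref{thm:1} and Corollary \ref{c:1}.}
By Theorem \ref{thm:4}, after dividing $M$ by $\sqrt t$ we may replace it by $Y+G$, where $Y$ is bounded and independent of $G$.
Given $Y$, the variance of $\av{w(Y+G)}$ is $O(n^{-2})$ by the Poincar\'e inequality. By (\ref{wick}) its mean equals $\av{w(Y)}$, plus a fixed
polynomial in the traces of shorter words, plus $O(n^{-1})$. So C2 and induction on the length show that the moments
of $Y$ converge in probability to those of a nonrandom $y$.

Along a subsequence of any given subsequence this convergence is almost sure, and we apply Proposition \ref{p:gin}
conditionally on $Y$. By (\ref{lln}) and Lemma \ref{l:dens}, assertion (i) holds with $\Omega=\Omega_y$ and
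$\rho=\sigma\mathbf 1_{\Omega_y}/\pi$. Assertion (ii) is the proposition itself; for $\beta=1$ the lower half-plane is covered by conjugation.
The corollary follows from case (b) and (\ref{realpts}) by cutting $\Delta$ into intervals of length $\ell/\sqrt n$,
as in the derivation of (\ref{lln}). $\square$

\medskip
\noindent{\it Proof of Theorem \ref{thm:2}.}
By Theorem \ref{thm:4} it suffices to prove the assertion for $Y+G$, uniformly over nonrandom $Y$ with $\|Y\|\le C$. Every bounded
sequence has a subsequence whose moments converge, so we may assume that we are in the setting of Proposition \ref{p:gin}.

Let $\Phi$ be a bounded continuous function of point configurations, and let $\Phi_i$ be its value on
$\{\sqrt{N_i}(z_j-z_i)/\delta_n\}_{j\ne i}$. For $z\in\Omega_y\setminus\mathbb R$ let $\mathcal D_z$ be the disc with center $z$ and radius $(n\sigma(z))^{-1/2}$.
By (\ref{lln}) with the radii $\delta_n\pm Cn^{-1/2}$, we have $N_i/(n\delta_n^2)\to\sigma(z)$ in probability, simultaneously for all
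$z_i\in\mathcal D_z$. The process $\Gin_2$ is stationary and has on average one point in the unit disc. So
Proposition \ref{p:gin} gives
\[
\E\sum_{z_i\in\mathcal D_z}\Phi_i\to\E\Phi(\Gin_2^{!}),
\]
locally uniformly in $z$. We integrate this against $\varphi\sigma/\pi$ with $\varphi\in C_c(\Omega_y\setminus\mathbb R)$ and obtain
\[
\E\,\frac1n\sum_i\varphi(z_i)\Phi_i\to\E\Phi(\Gin_2^{!})\,\frac1\pi\int\varphi\sigma .
\]
It remains to let $\varphi$ increase to $1$ on $\Omega_y\setminus\mathbb R$ and to use $\int\sigma=\pi$. $\square$

\medskip
\noindent{\it Proof of Theorem \ref{thm:3}.}
Let $Y$ be a real symmetric or Hermitian matrix with an invariant density of the form $\exp\{-cn\Tr Y^2-\psi(Y)\}$, where
$\psi$ is convex with values in $(-\infty,+\infty]$. We claim that $Y$ can be coupled with a GOE or GUE matrix $G'$ so that the increasingly ordered eigenvalues satisfy
\begin{equation}\label{gaps}
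\lambda_i(Y)-\lambda_j(Y)\le C(\lambda_i(G')-\lambda_j(G')),\qquad i>j.
\end{equation}
Indeed, by Caffarelli's theorem \cite{Ca} the optimal transport map from the law of $G'$ to that of $Y$ is monotone and $C$-Lipschitz.
By uniqueness it commutes with conjugations. So it maps diagonal matrices to diagonal matrices and commutes with permutations of their entries.
Comparing a diagonal matrix with the one in which two entries are exchanged, we get (\ref{gaps}).

By Pr\'ekopa's theorem, (\ref{gaps}) applies to each $M_i$. Integration by parts gives
$\E\,\partial_s\Re\Tr V(sM_1,\dots,sM_d)|_{s=1}\le Cn$, and then convexity gives $\E\av{M_i^2}\le C$.
Also $\mathrm{Var}\av{M_i}=O(n^{-2})$ by the Poincar\'e inequality. Together with (\ref{gaps}) this proves C1 for $M=M_1$, $B=(M_2,\dots,M_d)$.

We replace $M_1$ by $Y+\sqrt tG$. In the proof of Theorem \ref{thm:4} the pair $(Y,B)$ has a density proportional to $e^{-n^2F_t}$ on a convex
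subset of $\mathcal K$. Since $\|F_s\|_{\theta_1/2,4}\le C\|F_s\|_{\theta_1,3}$, Lemma \ref{l:norm} and (\ref{ode}) give
$\|F_t-F_0\|_{\theta_1/2,3}\le Ct$. On $\mathcal K$ the second derivative of a monomial $\mu$ in a direction $(K_1,\dots,K_d)$ is at most
$|\mu|^2(R+2)^{|\mu|}\sum\av{K_i^2}$ in modulus. By (\ref{eval}), the Hessian of $F_t-F_0$ is therefore bounded by $Ct\sum\av{K_i^2}$.
Fix $t$ so small that $F_t$ is uniformly convex on $\mathcal K$. Then (\ref{gaps}) applies to $Y$.

Define
\[
E(Y)=\min_{u>\lambda_{\max}(Y)}\big(u+t\av{(u-Y)^{-1}}\big),\qquad \gamma(Y)=t^{-1}\av{(u_*-Y)^{-3}}^{-1/3},
\]
where the minimizer $u_*$ solves $t\av{(u_*-Y)^{-2}}=1$. By (\ref{gaps}) and the semicircle law, for fixed small $\delta$ and with probability tending to one, at least
$c\delta^{3/2}n$ eigenvalues of $Y$ lie within $\delta$ of $\lambda_{\max}(Y)$. Then
$t\av{(\lambda_{\max}(Y)+\delta-Y)^{-2}}\ge ct\delta^{-1/2}/4>1$, and so
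\begin{equation}\label{regular}
u_*\ge\lambda_{\max}(Y)+\delta .
\end{equation}
For nonrandom bounded $Y$ satisfying (\ref{regular}), the variable $\gamma(Y)n^{2/3}(\lambda_{\max}(Y+\sqrt tG)-E(Y))$ converges to the
Tracy-Widom law. This is the edge universality theorem of \cite{AEKS} (see also \cite{LS}) for a Gaussian matrix with mean $Y$.
Condition (\ref{regular}) ensures that the solution of the Dyson equation is bounded near $E(Y)$, as required there.

Finally, $E(Y)$ is convex, being a partial minimum of a jointly convex function. On the set (\ref{regular}) its gradient
$tn^{-1}(u_*-Y)^{-2}$ has Hilbert-Schmidt norm at most $Cn^{-1/2}$. Hence on this set $E(Y)$ coincides with a $Cn^{-1/2}$-Lipschitz function,
whose variance is $O(n^{-2})$ by the Poincar\'e inequality. We take its mean as $E_n$. The same inequality shows that $\lambda_{\max}(Y)$ and all $\av{Y^j}$
concentrate. Therefore $\gamma(Y)-\gamma_n\to0$ in probability for some nonrandom $\gamma_n\asymp1$. $\square$

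\section{Auxiliary results}\label{sec:3}

\noindent{\it Proof of Lemma \ref{l:norm}.}
The numbers $\omega_l=(1+l)^{-2}$ satisfy
\begin{equation}\label{om}
\sum_{i=0}^{l-2}\omega_i\omega_{l-2-i}\le C\omega_l,\qquad
\omega_{l+l'-2}\le C\min(l,l')^2\omega_l\omega_{l'}\quad(l,l'\ge1).
\end{equation}
The expression $\mathcal L\mu$ is a sum over pairs of letters of $\mu$, and by (\ref{wick}) it has terms of three kinds.
\begin{itemize}
\item A word of length $l$ is split into words of lengths $i$ and $l-2-i$. For each $i$ this happens in at most $l$ ways. By (\ref{om}) the sum of the weights $\omega$ of
all such terms is at most $C|\mu|\omega(\mu)$.
\item A part of a word is transposed. These terms have total weight at most $Cn^{-1}|\mu|^2\omega(\mu)$.
\item Two words are joined. By (\ref{om}) these terms have total weight at most $Cn^{-2}|\mu|^4\omega(\mu)$.
\end{itemize}
For $|\mu|\le\sqrt n$ the sum is at most $C|\mu|\omega(\mu)$. Since $\mathcal L$ lowers the degree, the first bound follows.

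Let $|\mu'|\le|\mu|$. Each term of $\Gamma(\mu,\mu')$ joins a word of $\mu$ with a word of $\mu'$. The total weight is at most
$C|\mu||\mu'|^3\omega(\mu)\omega(\mu')$, and the degree is less than $|\mu|+|\mu'|\le2|\mu|$. Thus
$\|\Gamma(\mu,\mu')\|_{\theta,3}\le C\|\mu\|_{\theta,4}\|\mu'\|_{\theta,3}$, which gives the second bound. $\square$

\medskip
\noindent{\it Proof of Lemma \ref{l:dens}.}
Analyticity follows from the implicit function theorem. We use the spaces $L^1$, $L^2$ of the trace $\av\cdot$.
For $z\in\Omega_y$ put $K_z=HA^*$. Then $\|K_z\|_{L^2}^2=1-\eta^2h$, and the Schwarz inequality gives
\[
0<r\le\eta^2h,\qquad|p|^2\le h(1-\eta^2h),\qquad|q|\le1,\qquad h\ge1.
\]
So $0<\sigma\le1$ and $|b|\le2$. Differentiating $\av H=1$, we get $\partial_{\bar z}\eta^2=p/h$. It follows that $\phi(z)=\av{K_z}$ satisfies
\begin{equation}\label{dbar}
\partial_{\bar z}\phi=-\sigma,\qquad\partial_z\phi=\bar b\qquad\hbox{on }\Omega_y.
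\end{equation}
For $z\notin\Omega_y$ put $\eta=0$, $K_z=(y-z)^{-1}$, and again $\phi(z)=\av{K_z}$. Here also $\|K_z\|_{L^2}\le1$.

Let $z_0\notin\Omega_y$, $K=K_{z_0}$ and $w=z-z_0\to0$. Then $\eta(z)\to0$, since a positive limit point would imply $z_0\in\Omega_y$. We have
\[
K_z(y-z_0)=1-\eta^2H+wK_z,
\]
where the term with $\eta$ is absent for $z\notin\Omega_y$. The right side tends to $1$ in $L^1$. Hence $K_z\to K$ weakly in $L^2$, and $\phi$ is continuous
on $\mathbb C$. Multiplying by $K$ and taking the trace, we find
\begin{equation}\label{phi}
\phi(z)-\phi(z_0)=w\av{K_zK}-\eta^2\av{HK}.
\end{equation}
Thus the restriction of $\phi$ to $\mathbb C\setminus\Omega_y$ is Lipschitz and has the complex derivative $\av{K^2}$ at $z_0$.
In view of (\ref{dbar}), $\phi$ is Lipschitz on the whole plane. At a density point of $\mathbb C\setminus\Omega_y$ where $\phi$ is differentiable we have
$\partial_{\bar z}\phi=0$. So $\partial_{\bar z}\phi=-\sigma\mathbf 1_{\Omega_y}$ almost everywhere. Since $\phi(z)\sim-1/z$ at infinity, Stokes' formula gives
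$\int\sigma=\pi$.

For the last assertion let $z\in\Omega_y$. From $\av{K_zK^*}=1-\bar w\av{HK^*}$ and $\|K_z-K\|_{L^2}^2\ge0$ we obtain
\begin{equation}\label{sector}
\eta^2h\le2\Re(w\av{HK}),\qquad\hbox{and hence}\qquad\eta^2|\av{HK}|\le2|w|\,|\av{HK}|^2/h.
\end{equation}
Put $a=\av{|y-z_0|^{-2}K}$ if $|y-z_0|^{-2}\in L^2$, and $a=0$ otherwise. Let $w\to0$ along a sequence in the sector $\Re(wa)\le-|wa|/2$.
Passing to a subsequence, we may assume that $h\to\infty$ or that $h$ is bounded.

If $h\to\infty$, then $H/\sqrt h$ is bounded in $L^2$ and tends to zero in $L^1$. So it tends to zero weakly in $L^2$.
If $h$ is bounded, then $H\to|y-z_0|^{-2}$ weakly in $L^2$. So $\av{HK}\to a$, and (\ref{sector}) forces $a=0$.
In both cases $|\av{HK}|^2/h\to0$.

By (\ref{phi}) and (\ref{sector}), $\phi(z)=\phi(z_0)+w\av{K^2}+o(|w|)$ in the sector. Consider a disc in the sector whose radius and distance from $z_0$ are both
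of order $\delta$. By Stokes' formula, the integral of $\sigma\mathbf 1_{\Omega_y}$ over this disc is $o(\delta^2)$. $\square$

\medskip
\noindent{\it Proof of Lemma \ref{l:ferm}.}
Let $\Lambda$ also denote the diagonal matrix of the points $\lambda$, and put $L=Y_W\otimes1-1\otimes\Lambda$. We omit tensor factors $1$ below.
We start from the duality formulas (cf.\ \cite{Gr,MO,O})
\begin{equation}\label{dual}
\E D_W=\E_Q\det\begin{pmatrix}Q&L\\-L^*&Q^*\end{pmatrix}\ \ (\beta=2),\qquad
\E D_W=\E_Q\,\mathrm{Pf}\begin{pmatrix}Q&L\\-L^T&Q^*\end{pmatrix}\ \ (\beta=1).
\end{equation}
Here $Q$ is a complex $k\times k$ matrix, antisymmetric for $\beta=1$, with density proportional to $e^{-\beta n\|Q\|_2^2/2}$.
The sign of the Pfaffian is chosen so that it equals $\det L$ at $Q=0$. To verify (\ref{dual}) for $\beta=1$, write the determinants as integrals over
Grassmann vectors $\bar\psi_a,\psi_a$ and use
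\[
\E\,e^{\sum_a\bar\psi_aG_W\psi_a}=e^{-n^{-1}\sum_{a<b}(\bar\psi_a\cdot\bar\psi_b)(\psi_a\cdot\psi_b)}
=\E_Q\,e^{\sum_{a<b}(Q_{ab}\bar\psi_a\cdot\bar\psi_b-\bar Q_{ab}\psi_a\cdot\psi_b)}.
\]
The case $\beta=2$ is verified in the same way. Denote the block matrix in (\ref{dual}) by $\mathcal M(Q)$. Note that
\begin{equation}\label{M0}
\mathcal M_0:=\begin{pmatrix}\eta&A\\-A^*&\eta\end{pmatrix},\qquad
\mathcal M_0^{-1}=\begin{pmatrix}\eta\widetilde H&-AH\\HA^*&\eta H\end{pmatrix},\qquad\det\mathcal M_0=\det(|A|^2+\eta^2).
\end{equation}
Replacing $A$ by $A_W$ changes $\mathcal M_0^{-1}$ by a matrix of bounded rank and norm. So it changes $\av H$ and the traces (\ref{par}) by $O(1/n)$, uniformly in $W$.

\emph{Localization.} For $\beta=1$ let $P_0$ be the permutation matrix exchanging the conjugate points of $\Lambda$, so that $L^T=P_0L^*P_0$. For $\beta=2$ let $P_0=1$.
Put $\widehat Q=QP_0$. Permuting rows and columns and multiplying by the adjoint, we get
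\[
|\det\mathcal M(Q)|^2=\det\begin{pmatrix}LL^*+\widehat Q\widehat Q^*&[L,\widehat Q]\\ {}[L,\widehat Q]^*&L^*L+\widehat Q^*\widehat Q\end{pmatrix}.
\]
By the Schur complement formula and the inequality $1-x\le e^{-x}$, this is at most
\[
\det(LL^*+\widehat Q\widehat Q^*)\det(L^*L+\widehat Q^*\widehat Q)
\exp\big\{-cn\|[\Lambda,\widehat Q]\|_2^2/(1+\|Q\|^2)^2\big\}.
\]
The function $P\mapsto\log\det(L^*L+P)-n\tr P$ is concave on nonnegative $k\times k$ matrices. At $P=\eta^2$ its gradient is $O(\sqrt n)$, since $\av H=1$,
and near this point its Hessian is at most $-cn$. The same is true with $LL^*$. Moreover, Taylor's formula gives
$[e^{-nk\eta^2}\det(L^*L+\eta^2)]^{\beta/2}\asymp\mathcal E(\zeta)J(W)^{\beta k/2}$. Consequently
\begin{equation}\label{loc}
\big|e^{-n\|Q\|_2^2}\det\mathcal M(Q)\big|^{\beta/2}\le C\mathcal E(\zeta)J(W)^{\beta k/2}e^{-cn\min(\delta,\delta^2)},\qquad\delta=\mathrm{dist}(Q,\mathcal S).
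\end{equation}
In cases (a), (b) the manifold $\mathcal S$ consists of the matrices $\eta U$ with $U$ as in (\ref{E}). In case (c) write
\[
Q=\begin{pmatrix}Q_1&Q_0\\-Q_0^T&Q_2\end{pmatrix},
\]
with blocks corresponding to the upper and lower points of $\Lambda$. The commutator then controls $Q_1$ and $Q_2$, and
$\mathcal S=\{Q_1=Q_2=0,\ Q_0/\eta\hbox{ unitary}\}$. By (\ref{loc}), Laplace's method applies in a neighborhood of $\mathcal S$ of size $O(n^{-1/2})$.

\emph{Cases (a), (b).} We use the polar decomposition $Q=U(\eta+P/\sqrt n)$, $P=P^*$. For $\beta=1$ the matrix $U$ is antisymmetric and $P=U^*P^TU$.
Both $U$ and $P$ range over spaces of dimension $d_-$. By homogeneity the Jacobian is $C_{n,k}\eta^{d_-}(1+o(1))$. With $Z_U=U^*ZU$,
\[
\det\mathcal M(Q)=\det\Big(\mathcal M_0+n^{-1/2}\begin{pmatrix}P&-Z_U\\Z^\dagger&P\end{pmatrix}\Big),
\]
where $\mathcal M_0$ is built from $A_W$. We expand the logarithm to second order, using (\ref{M0}). The increment of
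$\log\det\mathcal M(Q)-n\|Q\|_2^2$ from its value at $P=Z=0$ equals
\begin{multline*}
-2\sqrt n\Re(\bar g\tr Z)-2\eta^2h\tr P^2+2\eta\tr P(pZ^\dagger+\bar pZ_U)\\
-\Re(\bar q\tr Z^2)+r\tr Z_UZ^\dagger+o(1).
\end{multline*}
This has to be multiplied by $\beta/2$. For $\beta=1$ the branch of the square root is fixed by the value at $Z=0$, where the Pfaffian is
$\prod_i\det(s_i^2+Q^*Q)^{1/2}>0$ and $s_i$ are the singular values of $A_W$.
The matrix $pZ^\dagger+\bar pZ_U$ lies in the complexification of the space of the $P$. So the Gaussian integral over $P$ equals a constant times
\[
(\eta^2h)^{-d_-/2}\exp\Big\{\frac\beta{4h}\tr(pZ^\dagger+\bar pZ_U)^2\Big\}.
\]
The powers of $\eta$ cancel, while $r$ and $q$ are replaced by $\sigma$ and $b$. Integration over $U$ gives the assertion.

\emph{Case (c).} At $Q_1=Q_2=0$ the integrand coincides with that of case (a) for $m$ points and the variable $Q_0$. The integrand is invariant under
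$Q\mapsto OQO^T$ for every unitary $O$ commuting with $\Lambda$. The choice $O=\diag(e^{i\vartheta},e^{-i\vartheta})$ fixes $Q_0$ and multiplies $Q_1,Q_2$ by $e^{\pm2i\vartheta}$.
So the exponent has no terms of first order in $(Q_1,Q_2)$. Its second order expansion is therefore that of case (a) plus a quadratic form in $\sqrt n(Q_1,Q_2)$.
By (\ref{loc}) this form has a negative definite real part, and its Gaussian integral is finite and nonzero.

This integral does not depend on the point of $\mathcal S$, because for $Z=0$ the
block diagonal matrices $O$ act transitively on $\mathcal S$. It converges as $n\to\infty$, because the coefficients of the form are normalized traces of products of continuous
functions of $Y$ and $Y^T=Y^*$. $\square$

\medskip
\noindent{\it Proof of Lemma \ref{l:bos}.}
Let $L_T$ be the operator $W\mapsto YW-WT$ on $\mathbb F^{n\times k}$, and put $H_T=(L_T^*L_T+\eta^2)^{-1}$. Let $\E_T$ refer to the centered Gaussian
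$W\in\mathbb F^{n\times k}$ with covariance $H_T/n$. Let $\pi_T$ be the density of $W^*W$ at the point $1$; this matrix ranges over a space of dimension $d_+$.
Passing to polar coordinates, we get
\begin{equation}\label{gauss}
I(T)=C_{n,k}\,e^{\beta nk\eta^2/2}(\det H_T)^{\beta/2}\,\pi_T\;\E_T\{J(W)^{\beta k/2}\,|\,W^*W=1\}.
\end{equation}
By Jacobi's identity for complementary minors and (\ref{M0}),
\begin{equation}\label{jac}
J(W)=\det\begin{pmatrix}\eta W^*\widetilde HW&-W^*AHW\\W^*HA^*W&\eta W^*HW\end{pmatrix}.
\end{equation}
This matrix is bounded and its Hermitian part is bounded below. Hence $c\le J\le C$.

\emph{The bound.} Put $T$ in Schur form. Then $L_T$ is block triangular, with diagonal blocks $Y-\lambda$ and scalar off-diagonal blocks.
For a block triangular matrix $L$ with diagonal blocks $L_1,L_2$ and upper block $K$,
\[
\det(|L|^2+\eta^2)=\det(|L_1|^2+\eta^2)\det\big(|L_2|^2+\eta^2+\eta^2K^*(L_1L_1^*+\eta^2)^{-1}K\big).
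\]
We use this to remove one block row at a time. Let $a_j$ be the sum of the squared moduli of the off-diagonal scalars in row $j$.
The $j$th step gains a factor of at least
\[
\Big(1+\frac{ca_j}{1+\sum_{i>j}a_i}\Big)^n\ge\Big(\frac{1+\sum_{i\ge j}a_i}{1+\sum_{i>j}a_i}\Big)^{cn}.
\]
Therefore
\[
\det H_T^{-1}\ge(1+N(T)^2)^{cn}\prod_{\lambda\in\Lambda}\det(|Y-\lambda|^2+\eta^2),
\]
and $e^{\beta nk\eta^2/2}(\det H_T)^{\beta/2}\le C\mathcal E(\zeta)^{-1}(1+N(T)^2)^{-cn}$.

Next, $H_T\ge c(1+\|T\|)^{-2}$. For a Hermitian $k\times k$ matrix $\Theta$, the operator $H_T^{1/2}\Theta H_T^{1/2}$ thus has at least $n$ eigenvalues of modulus at least
$c(1+\|T\|)^{-2}\|\Theta\|$. So
\begin{equation}\label{cf}
\big|\E_T\,e^{i\sqrt n\tr\Theta W^*W}\big|\le\big(1+cn^{-1}(1+\|T\|)^{-4}\|\Theta\|^2\big)^{-\beta n/4}.
\end{equation}
Fourier inversion gives $\pi_T\le Cn^{d_+/2}(1+\|T\|)^C$. Since $\|T\|\le C+N(T)$, we obtain (\ref{dom}).

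\emph{Cases (a), (b).} Expanding in $S/\sqrt n$ and using $\av{HA^*HA}=1-r$, we find
\begin{align*}
\log\det H_T^{-1}&=k\log\det(|A|^2+\eta^2)-2\sqrt n\Re(\bar g\tr S)+r\|S\|_2^2-\Re(\bar q\tr S^2)+o(1),\\
\E_TW^*W&=1+n^{-1/2}(\bar pS+pS^*)+O(n^{-1}).
\end{align*}
The characteristic function of $\sqrt n(W^*W-\E_TW^*W)$ is $\exp\{-h\tr\Theta^2/\beta\}+o(1)$. By (\ref{cf}) the densities converge uniformly, and so
\[
\pi_T=C_{n,k}\,h^{-d_+/2}\Big(\exp\Big\{-\frac\beta{4h}\tr(\bar pS+pS^*)^2\Big\}+o(1)\Big).
\]

It remains to find the last factor in (\ref{gauss}). Let $K$ be a bounded nonrandom matrix and let $\delta>0$ be fixed. Under the Gaussian law, $W^*KW$ deviates from its mean
$\av{KH}+o(1)$ by more than $\delta$ with probability $O(e^{-cn})$. This remains true under the condition $W^*W=1$.
Indeed, the event $\|W^*W-1\|\le1/n$ has probability at least $cn^{-d_+/2}$. For any value of $W^*W$ in this event, the conditional density of $W(W^*W)^{-1/2}$ is within a bounded
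factor of the conditional density for the value $1$. By (\ref{jac}) we conclude that
\[
J(W)=(rh+|p|^2)^k+o(1)=(h\sigma)^k+o(1)
\]
in conditional probability. Substituting these results in (\ref{gauss}) proves the assertion.

\emph{Case (c).} Identify $W=(W',W'')$ with $\widetilde W=(W'+iW'')/\sqrt2\in\mathbb C^{n\times m}$. The condition $W^TW=1$ becomes
$\widetilde W^*\widetilde W=1$, $\widetilde W^T\widetilde W=0$. For $S'=0$ the Gaussian law of $\widetilde W$ and the determinant in (\ref{gauss}) are those of case (a) with $m$ columns.
The substitution $\widetilde W\mapsto e^{i\vartheta}\widetilde W$, $S'\mapsto e^{2i\vartheta}S'$ preserves the Gaussian weight. This symmetry has three consequences.
\begin{itemize}
\item The expansion of $\log\det H_T$ acquires only a quadratic form in $S'$.
\item To order $n^{-1/2}$, the mean of $\widetilde W^*\widetilde W$ does not depend on $S'$, and the mean of $\widetilde W^T\widetilde W$ is linear in $S'$.
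\item The fluctuations of these two matrices are asymptotically uncorrelated.
\end{itemize}
By the local limit theorem as above, $\pi_T$ acquires only a positive constant factor and the exponential of a quadratic form in $S'$.
By second order perturbation theory,
\[
\sqrt n\sum_j\zeta_j=\sqrt n\tr S+\|S'\|_2^2/(z-\bar z)+o(1),
\]
so $\mathcal E(\zeta)$ contributes one more quadratic form in $S'$. Finally, the entries in (\ref{jac}) concentrate as before, and $J(W)$ converges to a positive constant
that does not depend on $S,S'$. All the coefficients converge, for the same reason as in Lemma \ref{l:ferm}. $\square$

\medskip
\noindent{\it Proof of Lemma \ref{l:spin}.}
By (\ref{unsigned}), the number of rescaled eigenvalues in a bounded set has bounded moments of all orders. Put
\[
s(x)=\mathrm{sign}\det\big(X-z-x/\sqrt{n\sigma(z_0)}\big),\qquad x\in\mathbb R.
\]
The bound (\ref{unsigned}) with $k=2$ shows that in the limit no two real points merge and no conjugate pair falls onto the axis.
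So along a subsequence the real points, the points of the open upper half-plane and the function $s$ converge jointly in distribution.
The limiting $s$ changes sign exactly at the real points. We pass to such a limit for the Ginibre matrix as well, and denote the corresponding expectation by $\E^0$.
All real arguments below avoid the countable set of fixed discontinuities of $s$.

Let $\Phi$ be $1$ or a product of linear statistics with compact supports in the open upper half-plane. For $x_1\le\dots\le x_{2j}$ put
\[
F_j(x_1,\dots,x_{2j})=\E\,\Phi\prod_is(x_i)-\E^0\,\Phi\prod_is(x_i).
\]
If the rescaled real points of $\Lambda$ are $x_1<\dots<x_{2j}$, then $\epsilon(\Lambda)=(-1)^j\prod_is(x_i-0)$. Also, $s(b)-s(a)$ is the sum of $-2s(x-0)$ over the
real points $x\in(a,b)$. So (\ref{univ}) shows that $F_0=0$, and that
\begin{equation}\label{box}
\Delta_1\cdots\Delta_{2j}F_j=0\qquad\hbox{whenever }a_1\le b_1\le a_2\le\dots\le b_{2j}.
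\end{equation}
Here $\Delta_i$ is the difference of the values at $x_i=b_i$ and $x_i=a_i$.

First take $j=1$ and $\Phi=1$. Then $F_1(x,x)=0$, and (\ref{box}) gives $F_1(a,c)=F_1(a,b)+F_1(b,c)$. Thus $F_1(a,b)=f(a)-f(b)$ with a bounded function $f$.
Choose $u_i\downarrow-\infty$ such that $u_i-u_{i+1}\to\infty$ and $f(u_i)$ converges. By (\ref{realpts}), both $\E^0s(u_i)s(u_l)$ and $\E s(u_i)s(u_l)$ tend to zero as
$i,l\to\infty$, $i\ne l$. Hence $s(u_i)\to0$ weakly in $L^2$ in both models.

Now let $\Phi$ be arbitrary and assume that $F_{j-1}=0$. Since $s^2=1$, the function $F_j$ vanishes when two neighboring arguments coincide.
Taking $a_1=u_i\to-\infty$ in (\ref{box}), we get $\Delta_2\cdots\Delta_{2j}F_j(b_1,\cdot)=0$. Taking $a_2=b_1$, we get $\Delta_3\cdots\Delta_{2j}F_j(b_1,b_2,\cdot)=0$.
Continuing in this way, we obtain $F_j=0$.

The local counts of $\Gin_1$ have exponential moments, because its kernel is locally bounded. So $F_0=0$ identifies the law of the non-real points, and the functions $\Phi$ span
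a dense subspace of the corresponding $L^2$. Then the equalities $F_j=0$ identify the joint law of the non-real points and of the parities of the numbers of real points in intervals.
The real points are simple, so these parities determine them. Thus every subsequential limit is $\Gin_1$. $\square$

\medskip
\noindent{\it Proof of Proposition \ref{p:conf}.}
The density (\ref{model0}) is integrable by H\"older's inequality. It is stationary for the diffusion $dM_s=v(M_s)\,ds+dG_s$ with
\[
v(M)=-\tfrac14\nabla\Re\Tr V=-\tfrac l2M(M^*M)^{l-1}+O\big((1+\|M\|)^{2l-2}\big),
\]
where the remainder is estimated in the operator norm. The process $K_s=M_s-G_s$ is differentiable. The right derivative of $\|K_s\|$ equals $\Re\,u^*v(K_s+G_s)u'$
for a pair of unit singular vectors $u,u'$ belonging to the largest singular value of $K_s$. By Young's inequality it is at most
\[
-c\|K_s\|^{2l-1}+C(1+\|G_s\|)^{2l-1}.
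\]
So the diffusion does not explode. Since $2l-1>1$, we also have $\|M_1\|\le C(1+\sup_{s\le1}\|G_s\|)$ for every initial value. The right side is bounded with probability
$1-O(e^{-cn})$, and by stationarity C1 follows. $\square$

\end{document}
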